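\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\begin{document}
\begin{center}
{\large\bf Arnold diffusion at maximal speed in generic reversible systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\em We prove the reversible version of Arnold's diffusion conjecture for smooth perturbations of
non-degenerate integrable systems with three or more frequencies. For an open and dense set of perturbations
and all small $\eps$, the actions follow every path, with a prescribed accuracy, at a speed of order $\eps$.}\\

Let $B\subset\R^m$ be open and connected, and let $\T^n=\R^n/2\pi\Z^n$. The nearly integrable system
\begin{equation}\label{sys}
\dot\theta=\omega(I)+\eps g(\theta,I),\qquad \dot I=\eps f(\theta,I),\qquad (\theta,I)\in\T^n\times B,
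\end{equation}
is {\em reversible} if $g$ is even and $f$ is odd in $\theta$. The involution $\theta\mapsto-\theta$ then reverses
time. We write ${\cal R}^r$, $r=1,\dots,\infty$, for the space of such pairs $(g,f)$ of class $C^r$, with the
compact-open $C^r$-topology. We fix a $C^\infty$ frequency map $\omega:B\to\R^n\setminus\{0\}$ such that
\begin{equation}\label{nd}
\omega,\ \partial\omega/\partial I_1,\ \dots,\ \partial\omega/\partial I_m\quad\mbox{span $\R^n$ at every point of $B$.}
\end{equation}
This includes the Kolmogorov and the isoenergetic non-degeneracy conditions. No convexity is assumed.

If the perturbation is smooth enough, most of the tori $I=const$ survive, as they do in the Hamiltonian case
\cite{Mo,S86,BHS}. For $n\geq3$ they do not divide the phase space. Arnold conjectured \cite{A64,A94} that,
for a generic Hamiltonian perturbation and all small $\eps\neq0$, some orbit connects given neighbourhoods of any two
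tori on a connected energy level. For smooth convex Hamiltonians, versions of this statement for ``cusp-residual''
sets of perturbations were announced by Mather \cite{Ma} and proved in \cite{KZ,C,CX}; in particular, Kaloshin and Zhang
\cite{KZ} obtained $\delta$-dense orbits for two and a half degrees of freedom. A proof for analytic Hamiltonians is
presented in the recent preprint \cite{X}. For steep analytic Hamiltonians the diffusion is exponentially slow \cite{N}.

These results do not apply to a generic reversible perturbation, which is not Hamiltonian. In the reversible case
the direction of the averaged force is not tied to the resonance vector. It has long been known that this removes the
basis of Nekhoroshev's estimate, since the actions may slide along a resonance; see \cite[\S4.2.5]{BHS} and
\cite{S98,S16}. Such sliding was also studied for volume-preserving maps \cite{GM}, and it was proved to be generic for a
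class of non-convex Hamiltonians \cite{BK}. It gives only a local instability. To travel through $B$, an orbit must
change from one resonance to another. It must also cross the low-order resonances, where the force is far stronger than
the one that makes it slide. To our knowledge, Arnold's question has remained open for reversible systems, for every
$n\geq3$ and on any time scale. We answer it as follows.\\

\noindent{\bf Theorem 1.} {\em Let $n\geq3$ and $r=1,\dots,\infty$. For every compact $K\subset B$ and every $\delta>0$
there is an open and dense set ${\cal U}\subset{\cal R}^r$ such that each $(g,f)\in{\cal U}$ admits constants
$\eps_0,C>0$ with the following property. For every $0<|\eps|<\eps_0$ and every $1$-Lipschitz path $\gamma:\R\to K$,
system (\ref{sys}) has a solution such that
$$|I(t)-\gamma(s(t))|<\delta\qquad\mbox{for all }t\in\R,$$
where $s$ is a piecewise linear change of time with $C^{-1}|\eps|\leq\dot s\leq C|\eps|$.}\\

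The order of the speed cannot be improved, because $\dot I=O(\eps)$. The statement is false for $n=2$, as we explain at the end.

We derive Theorem 1 from Theorem 2, which describes the passage through a double resonance, and Theorem 3, which joins
such passages together. Between the double resonances, a resonant phase is kept near a {\em non-symmetric} equilibrium
of the averaged system, created by small high-order harmonics. Reversibility imposes no restriction near such an
equilibrium; this device was used in \cite{GLRT} to produce sinks and sources near elliptic points. The use of a net of
resonances, and of a second-order system on $\T^2$ at its nodes, follows \cite{Ma,KZ}. Steering by capture into resonance
was proposed in \cite{VM}.

For $k\neq0$ put $x_k(I)=k\cdot\omega(I)$ and $\Sigma_k=\{x_k=0\}$. By (\ref{nd}), if several linearly independent
vectors $k$ are orthogonal to $\omega(P)$, then the corresponding differentials $dx_k$ are independent at $P$.
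Let ${\cal S}$ be a finite set of pairwise non-parallel primitive integer vectors. We call the resonances $\Sigma_k$,
$k\in{\cal S}$, {\em strong}. A {\em network} is a finite graph embedded in $B$ whose edges are smooth arcs with distinct ends,
each with a label $\ell\in\Z^n\setminus\{0\}$, such that:
\begin{itemize}
\item An edge with label $\ell$ lies in $\Sigma_\ell$. It meets the strong resonances only at interior points,
transversely, and one at a time. These points are called {\em crossings}.
\item Each vertex lies on $\Sigma_\ell\cap\Sigma_{\ell'}$ for two independent integer vectors $\ell,\ell'$. Every edge at this
vertex has the label $\ell$ or $\ell'$ and is transverse there to $\Sigma_{\ell'-\ell}$.
\end{itemize}
Vertices and crossings are called {\em nodes}. To each node we attach a pair $(k,\ell)$ of independent vectors. At a
crossing these are the strong vector and the label of the edge; at a vertex, $k=\ell'-\ell$. A walk is a sequence of
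oriented edges, each starting where the previous one ends.\\

\noindent{\bf Lemma 1.} {\em Given $K$, $\delta$ and ${\cal S}$, there are a network and $\Delta>0$ with the following
property. For every $1$-Lipschitz $\gamma:\R\to K$ there is a bi-infinite walk, divided into consecutive non-empty blocks of
uniformly bounded length, such that every point of the $j$-th block is within $\delta/2$ of every point of
$\gamma([j\Delta,(j+1)\Delta])$.}\\

{\em Proof.} By (\ref{nd}), the map $[\omega]:B\to\R P^{n-1}$ is a submersion. Cover $K$ by convex charts of
diameter less than $\delta/2$ in which this map is a linear projection to an affine chart. In such a chart every $\Sigma_\ell$ is a
hyperplane or is empty. Choose $\Delta$ so that each ball of radius $5\Delta$ centred in $K$ lies in a chart.

Since $n\geq3$, we can choose finitely many short arcs $A_i\subset\Sigma_{\ell_i}$, with pairwise non-parallel integer $\ell_i$,
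on which $[\omega]$ is an immersion. We require that $A_i$ miss the strong resonances and all
$\Sigma_{\ell_j}$ with $j\neq i$, and that each ball of radius $\Delta$ centred in $K$ contain two of the arcs. Call $A_i$ and $A_j$, $i\neq j$,
neighbours if they lie in one ball of radius $2\Delta$ centred in $K$. For each such pair fix a chart that contains the concentric ball of
radius $5\Delta$.

We join the neighbours inside their charts, one pair at a time, and keep every arc transverse to the strong
resonances and to the resonances that carry the other arcs. Take interior points of $A_i$ and $A_j$. Let $\omega_i,\omega_j$ be the frequencies at these
points, and $\omega_i',\omega_j'$ their derivatives along the arcs. The vectors $\omega_i,\omega_i'$ are independent
and orthogonal to $\ell_i$, while $\ell_i\cdot\omega_j\neq0$. Hence $\omega_i'\notin{\rm span}(\omega_i,\omega_j)$, and the same
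holds for $\omega_j'$. Thus $\Sigma_\ell$ crosses both arcs transversely at interior points for a non-empty open cone of vectors
$\ell$.

By Sard's theorem, the following conditions hold on an open dense part of this cone: $\Sigma_\ell$ is transverse to all
existing arcs; it misses the finitely many points where an existing arc meets a strong resonance or the resonance of another
arc; and $\ell$ is not in the span of two vectors taken from ${\cal S}$ and the existing labels. Take an integer $\ell$ with these
properties and join a point of $A_i\cap\Sigma_\ell$ to a point of $A_j\cap\Sigma_\ell$ by a straight segment. It lies in $\Sigma_\ell$. No strong or
previously used resonance contains both its ends, so it is transverse to all of them. The pairwise intersections of strong
resonances have codimension two in $\Sigma_\ell$ or miss it. We avoid them by a $C^1$-small deformation of the segment in $\Sigma_\ell$
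with fixed ends.

Declare the intersection points of the arcs to be vertices and delete the loose ends. This gives a network. Given $\gamma$, choose
$A_{i(j)}$ in the $\Delta$-ball about $\gamma(j\Delta)$, with $i(j+1)\neq i(j)$. The $j$-th block runs along $A_{i(j)}$
and then along the arc that joins it to $A_{i(j+1)}$. The block and $\gamma([j\Delta,(j+1)\Delta])$ lie in one chart. $\;\;\Box$\\

We now describe the perturbation. Let $(g,f)\in{\cal R}^r$ be given. We keep $g$ and look for a $C^\infty$ field $f^*$ that is
$C^r$-close to $f$ on a given compact set. It is enough to do this for finite $r$. First approximate $f$ by a finite sum
$f_0=\sum f_k(I)\sin(k\cdot\theta)$ with smooth coefficients. Let ${\cal S}$ consist of the primitive directions of its
harmonics, and take the network given by Lemma 1.

An edge with one of its two orientations will be called a {\em channel}. Assign distinct numbers $\psi_c\in(0,\pi)$ to
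the channels $c$, and choose two more such numbers $\psi_+,\psi_-$. Take $\sigma>0$ so that the closed intervals of radius $3\sigma$
about all these numbers are disjoint and lie in $(0,\pi)$. For a channel with label $\ell$ put
$$\zeta_c=\ell\cdot\theta-\psi_c\pmod{2\pi}.$$
Let $\chi:\R\to[0,1]$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. In expressions
containing a cut-off, angles are taken in $(-\pi,\pi]$.

Near the channel $c$ choose coordinates $I=(x,y,z)\in\R\times\R\times\R^{m-2}$ such that $x=x_\ell$, the channel
is a positively oriented interval of the $y$-axis, and
\begin{equation}\label{yk}
y-y(P)=e_c\,x_k,\qquad e_c=e_c(P)=\pm1,
\end{equation}
near each of its nodes $P$. This is possible by the transversality conditions. Let $L$ be the least $y$-distance between
consecutive nodes, and let $C_1$ bound the Lipschitz constants of the transitions between these coordinate systems near the nodes.
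Fix $\Lambda>0$ with $C_1e^{-\Lambda L/2}<1/2$, and put
$$X_c=\partial_x,\qquad Y_c=\partial_y-\Lambda z\,\partial_z.$$
For each node $P$ take a cut-off function $\kappa_P(I)\in[0,1]$ equal to $1$ near $P$. The supports are to be disjoint and so small that
${\rm supp}\,\kappa_P$ meets only the edges containing $P$, and (\ref{yk}) holds on it. Then cut off $X_c$ and $Y_c$ outside a
thin neighbourhood of their edge. We take these neighbourhoods so thin that they miss ${\rm supp}\,\kappa_P$ when $P$ is not on the edge, and
that those of different edges meet only where $\kappa_P=1$ for a common vertex $P$.

At a node $P$ with the pair $(k,\ell)$, put $\varphi=k\cdot\theta$ and $\psi=\ell\cdot\theta$. Let $F(\varphi)$ be the sum of the harmonics of
$f_0(\cdot,P)$ parallel to $k$. Define an even periodic function $V$ and an odd periodic function $b$ by
$$-V'(\varphi)=dx_k(F(\varphi)),\qquad b(\varphi)=dx_\ell(F(\varphi)),\qquad\max V=0.$$
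By adding to $f_0$ the product of $\kappa_P$ and a small odd vector function of $\varphi$, we can make any small change of $V$ and $b$
that respects their parity. Replacing $\varphi$ by $\varphi+\pi$ if necessary, we may therefore assume that one of two cases occurs:
\begin{itemize}
\item[(S)] $V$ vanishes only at $\pi$, and $V''(\pi)<0$;
\item[(A)] $V$ vanishes only at $\pm\varphi_*$, where $0<\varphi_*<\pi$, $V''(\varphi_*)<0$ and $b(\varphi_*)\neq0$.
\end{itemize}
At a vertex $F$ was zero. There we take $b=0$ and let $V$ be a small negative multiple of $1+\cos\varphi$, so (S) holds without a
shift of $\varphi$. We keep the name $f_0$ for the modified field and set
\begin{equation}\label{fstar}
\begin{array}{l}
f^*(\theta,I)=f_0(\theta,I)+f_1(\theta,I)-f_1(-\theta,I),\\[4pt]
\displaystyle f_1=A\sum_c\chi(\zeta_c/\sigma)\,(\zeta_cX_c+\nu Y_c)+\sum_P\kappa_P\,H_P(\varphi,\psi),\\[4pt]
\displaystyle A=\sum_P\kappa_P\,q_P(\varphi)+q_0\Big(1-\sum_P\kappa_P\Big).
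\end{array}
\end{equation}
Here $q_0,\nu\in(0,1)$ are small, and each term indexed by $P$ is written in the angles $\varphi,\psi$ of that node.
The function $H_P$ takes values in a fixed plane, which we identify with $\R^2$ by means of $(dx_k,dx_\ell)$ at $P$.

It remains to choose $q=q_P$ and $H=H_P$. We call them {\em admissible} if they are smooth and, for some $w<\sigma/2$:
$q$ is even, non-zero, supported in $|\varphi|<w$, and $0\leq q\leq1$; $H$ is supported in the {\em strip} $|\varphi|\leq2w$; and both
$H(\varphi,\psi)$ and $H(-\varphi,-\psi)$ vanish wherever $|\zeta_c|\leq\sigma/4$ for a channel $c$ containing $P$.

Let $F_P(\varphi,\psi)$ be what remains of $f^*(\cdot,P)$ when the harmonics of $f_0$ not parallel to $k$ are omitted. None of the omitted harmonics
is resonant at $P$. In the time $\tau=\sqrt\eps\,t$, the motion near $P$ will be approximated by the {\em limit system}
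\begin{equation}\label{lim}
\varphi''=dx_k(F_P(\varphi,\psi)),\qquad \psi''=dx_\ell(F_P(\varphi,\psi)).
\end{equation}
A channel $c$ containing $P$ has the label $\ell+p_ck$ with $p_c\in\{0,1\}$, so $\zeta_c=\psi+p_c\varphi-\psi_c$. Its {\em window} is the part of the
strip where $|\zeta_c|<\sigma$. By the choice of $\sigma$, the terms of the other channels and the mirror images of all channel terms vanish in this window.
Hence outside the strip, and also in the window of $c$ away from the support of $H$ and its mirror image, system (\ref{lim}) reads
\begin{equation}\label{win}
\varphi''=-V'(\varphi)+\nu e_c\,q(\varphi),\qquad \zeta_c''=q(\varphi)\,\zeta_c+b_c(\varphi),
\end{equation}
where $b_c=b-p_cV'$. The first equation does not involve $\zeta_c$, and the second is linear. Put $E=\frac12\varphi'^2+V(\varphi)$.
By (\ref{yk}), an orbit that approaches $P$ along $c$ has $e_c\varphi'<0$, so it loses the energy $\nu\int q\,d\varphi$ at each revolution. We
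control $\zeta_c$ by the following standard fact.\\

\noindent{\bf Lemma 2.} {\em Let $0\leq Q(\tau)\leq1$ and $\int_\tau^{\tau+l}Q\geq\alpha>0$ for all $\tau$. Then, with $C$ depending only on $l$ and $\alpha$:\\
(a) the equation $\xi''=Q\xi$ has a positive solution with $C^{-1}\leq\xi'/\xi\leq1$, and every solution bounded as $\tau\to-\infty$ is a multiple of it;\\
(b) for bounded $h$, the equation $\zeta''=Q\zeta+h$ has exactly one bounded solution; it satisfies $|\zeta|+|\zeta'|\leq C\sup|h|$, and
$|h|\leq\beta Q$ implies $|\zeta|\leq\beta$;\\
(c) if uniformly bounded pairs $(Q_i,h_i)$ with the same $l,\alpha$ converge weakly-$*$ to $(Q,h)$, then their bounded solutions converge to that of
$(Q,h)$ in $C^1$ on compact intervals.}\\

{\em Proof.} The Riccati equation $\varrho'=Q-\varrho^2$ preserves $[0,1]$ in forward time, so it has a solution that stays in $[0,1]$ on the whole line.
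This solution satisfies $\varrho'\geq Q-\varrho$, hence $\varrho\geq\alpha e^{-l}$. Put $\xi=\exp\int\varrho$. Reversing time gives a
positive solution that decreases exponentially, and (a) follows. The Green function built from these two solutions has constant sign and decays
exponentially. Since $\zeta=1$ corresponds to $h=-Q$, we get (b). Item (c) follows from the Arzel\`a--Ascoli theorem and uniqueness. $\;\;\Box$\\

\noindent{\bf Theorem 2.} {\em At each node $P$ there are admissible $q,H$, arbitrarily small in $C^r$, such that the following holds for all
small $\nu>0$. Let $c,c'$ be channels containing $P$, with $c=c'$ if $P$ is a crossing. Let $\varphi_-$ be any solution of the first equation in (\ref{win})
with $e_c\varphi_-'\to-\infty$ as $\tau\to-\infty$. Then (\ref{lim}) has a solution $(\varphi,\psi)$ with these properties.\\
1. Until the energy first drops to $1$, we have $\varphi=\varphi_-$ and equations (\ref{win}) hold for $c$. For all large $\tau$ they hold for $c'$, and
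$e_{c'}\varphi'\to+\infty$.\\
2. The real lifts $\zeta$ of $\zeta_c$ in the past and of $\zeta_{c'}$ in the future which solve (\ref{win}) satisfy $|\zeta|+|\zeta'|\to0$ as $|\varphi'|\to\infty$,
uniformly in $\varphi_-$.\\
3. Near the curve $(\varphi(\tau),\psi(\tau))$, the $\psi$-derivative of the right-hand side of (\ref{lim}) equals $(0,q(\varphi))$. The function
$Q=q(\varphi(\tau))$ satisfies the hypothesis of Lemma 2, uniformly in $\varphi_-$.}\\

{\em Proof.} We first construct a connecting solution for $\nu=0$ at a small energy $E_0>0$. A {\em passage} is a maximal time interval spent in the
strip, and a {\em gap} is the interval between two passages. Since $V(0)<0$, for small $w$ every passage with positive or small negative energy lasts $O(w)$.

Consider a rotation with energy $E>0$, period $T(E)$ and $\varphi(0)=0$. The function $b_c(\varphi(\tau))$ is odd and periodic, so it is the second
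derivative of an odd periodic function $\zeta^0$. Let $\zeta_E$ be the bounded, hence periodic, solution of the second equation in (\ref{win}). The
difference $\zeta_E-\zeta^0$ solves the equation of Lemma 2(b) with $h=Q\zeta^0$. Therefore, during the passages,
\begin{equation}\label{per}
|\zeta_E|\leq2\sup_{\rm passages}|\zeta^0|\leq Cw\int_0^{T(E)}|b_c(\varphi(\tau))|\,d\tau .
\end{equation}

{\em Case (S).} Since $b_c(\pi)=0$, the integral in (\ref{per}) is at most $\int|b_c|(-2V)^{-1/2}d\varphi<\infty$. Thus, for small $w$, we have
$|\zeta_E|<\sigma/4$ during the passages, for all $E>0$. Fix any $C^r$-small $q$ of the required form and put
$$H=\sum_\pm q(\varphi)\,\chi\Big(\frac{\psi-\psi_\pm}{\sigma}\Big)\,(\pm a,\ \psi-\psi_\pm),\qquad a\int q\,d\varphi=2E_0.$$
This $H$ is admissible and small. It creates two more windows, in which (\ref{win}) holds with $p_\pm=0$ and with $\pm a$ in place of $\nu e_c$.

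We prescribe a window $j(i)$ for the $i$-th passage, $i\in\Z$. If $e_{c'}=-e_c$, we use $c$ for $i<0$ and $c'$ for $i\geq0$. If $e_{c'}=e_c$, we use $c$
for $i<0$, the extra window with the sign $e_c$ for $i=0,1$, and $c'$ for $i>1$. Let $\varphi(\tau)$ solve the first equation in (\ref{win}), with the force
of the prescribed window at each passage, and enter passage $0$ with energy $E_0$ in the direction $-e_c$. We lift $\varphi$ so that this passage takes place near $0$.
In the first itinerary the energy is constant. In the second it drops to $-E_0$ at passage $0$, the orbit turns back near the maximum of $V$, and passage $1$ restores
the energy $E_0$. In both cases the final direction is $e_{c'}$.

Let $\Psi(\tau)$ equal $\psi_j-p_j\varphi(\tau)$ while the window $j$ is in use. In the one or two gaps where the window changes, interpolate by a
partition of unity in $\tau$ that varies only strictly inside these gaps. The equation for $\zeta=\psi-\Psi$ is then
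\begin{equation}\label{itin}
\zeta''=q(\varphi)\,\zeta+h,\qquad h=b(\varphi)-\Psi''-\nu p_je_j\,q(\varphi).
\end{equation}
The last term is absent for the extra windows, and for now $\nu=0$. The function $h$ is bounded. Let $\zeta$ be the bounded solution, and let $Z$ be the supremum of
$|\zeta|$ over all passages. If $Z<\sigma$, then $(\varphi,\zeta+\Psi)$ does pass through the prescribed windows, so it solves (\ref{lim}).

We estimate $Z$ as $E_0\to0$ with $q$ fixed; this is an anti-integrable limit in the sense of \cite{AA}. The constants $C$ below do not depend on
$w$, $q$ or $E_0$. In a gap, $\psi''=b(\varphi)$. Since $b(\pi)=0$ and $V''(\pi)<0$, the quantity $|b(\varphi(\tau))|$ decays exponentially with the distance from $\tau$ to
the ends of the gap. Let $\beta_i$ be the value of $\psi'$ at the midpoint of the gap that follows passage $i$. Then the integral of $|\psi'-\beta_i|$ over
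this gap is at most $C$. The increment of $\psi$ over the gap is at most $C+2Z$ in absolute value, and the length of the gap tends to infinity. Hence
$|\beta_i|\leq o(1)(1+Z)$, uniformly in $i$. Integration between consecutive midpoints gives
$$\int q(\varphi)\,\zeta\,d\tau=\beta_i-\beta_{i-1}-\int b(\varphi)\,d\tau .$$
The last integral tends to the integral of $b$ along the separatrix, which is zero because $b$ is odd and $V$ is even. As $\int q(\varphi)\,d\tau$
stays away from zero, each passage contains a moment when $|\zeta|\leq o(1)(1+Z)$. During the passage $|\zeta'|\leq C(1+Z)$, so
$$Z\leq(Cw+o(1))(1+Z).$$
Choosing first $w$, then $q$, and then $E_0$, we obtain $Z<\sigma$.

{\em Case (A).} Here $P$ is a crossing, $c=c'$ and $p_c=0$. Near the maximum of $V$ the angle $\psi$ now has a non-zero acceleration, and the previous argument fails.
Instead, we make both angles stop at the same moment. The function $H$ will be a sum of two terms, one for each channel through $P$. We describe the term for
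$e_c=-1$; the other is constructed in the same way after the change $\varphi\mapsto-\varphi$.

Put $\lambda=\sqrt{-V''(\varphi_*)}$, $b_*=b(\varphi_*)$ and $T=T(E_0)=\frac2\lambda\log\frac1{E_0}+O(1)$. Choose
$$w=T^{-2},\qquad w_1=w^{r+4},\qquad q(\varphi)=w^{r+1}\chi(2\varphi/w).$$
Then $q\to0$ in $C^r$ as $E_0\to0$. Since $T(E)$ decreases, (\ref{per}) gives $\zeta_E=O(1/T)$ during the passages, for all $E\geq E_0$.

Take the rotation with energy $E_0$, $\varphi(0)=0$ and $\varphi'>0$, and let $\tau_0$ be the time when $\varphi=w$. Normalize the solution $\xi$ of Lemma 2(a)
by $\xi(\tau_0)=\sigma/2$. We claim that
\begin{equation}\label{gap}
\xi(\tau)\leq\sigma/2-10w_1\qquad\mbox{for }\tau\leq\tau_0-T/2 .
\end{equation}
As $\xi$ increases, this is clear if $\xi(\tau_0-T/2)\leq\sigma/4$. Otherwise
$$\xi(\tau_0)-\xi(\tau_0-T/2)\geq\int_0^{\tau_0}(\tau_0-\tau)\,q(\varphi)\,\xi\,d\tau\geq C^{-1}w^{r+3},$$
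and (\ref{gap}) follows again. Put $\zeta_1=\zeta_{E_0}(\tau_0)+\sigma/2$ and
$$H=\Big(-a\,\chi\Big(\frac{\varphi-w}{w_1^2}-2\Big)\,\chi\Big(\frac{\zeta_c-\zeta_1}{w_1}\Big),\ 0\Big).$$
This term is admissible, and it acts only in the {\em band} $w\leq\varphi\leq w+4w_1^2$.

Let $\zeta=\zeta_{E_0}+\xi$ for $\tau\leq\tau_0$, and continue the solution by (\ref{lim}). Since $\zeta'=O(T)$, we have $|\zeta|\leq\sigma/2+O(1/T)$ during the
passage containing $\tau_0$, which we number $0$, and during all earlier ones. Across the band, $\zeta$ and $\zeta_{E_0}$ vary by $O(Tw_1^2)=o(w_1)$. By (\ref{gap}),
$|\zeta-\zeta_1|>2w_1$ in the band at all earlier passages, so $H$ does not act there. At passage $0$ we have $|\zeta-\zeta_1|<w_1$ in the band, and the energy drops to the
value $-E_1$ given by $aw_1^2\int\chi=E_0+E_1$.

For small $E_1>0$ the angle $\varphi$ stops near $\varphi_*$ at a time $\tau_0+T_1$, where $T_1=\frac1{2\lambda}\log\frac1{E_1}+O(1)$ depends continuously on $E_1$. The
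integral of $|b(\varphi)-b_*|$ over $[\tau_0,\tau_0+T_1]$ is $O(1)$. The same is true over $[0,T/2]$ along the original rotation. Since $\zeta^0(0)=\zeta^0(T/2)=0$,
$$(\zeta^0)'(0)=-\frac2T\int_0^{T/2}\Big(\frac T2-\tau\Big)\,b(\varphi)\,d\tau=-\frac{b_*T}4+O(1).$$
Both $\xi'(\tau_0)$ and $(\zeta_{E_0}-\zeta^0)'$ are $O(1)$, the latter because $\zeta_{E_0}-\zeta^0$ is periodic with second derivative $q\zeta_{E_0}$. Thus
$$\zeta'(\tau_0+T_1)=b_*\,(T_1-T/4)+O(1).$$
As $b_*\neq0$, this vanishes for some $E_1$ with $T/8\leq T_1\leq T/2$. Fix this $E_1$. Then $E_0+E_1=O(e^{-\lambda T/4})$, while $w_1$ is a power of $1/T$.
Hence $H\to0$ in $C^r$.

At the time $\tau_0+T_1$ both velocities vanish. The right-hand side of (\ref{lim}) does not depend on the velocities, so the solution then retraces its own path. Its itinerary
is the window $c$ at every passage, with the force $H$ acting at passages $0$ and $1$. The function $\zeta$ is the bounded solution of (\ref{itin}) with $\Psi=\psi_c$.

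{\em Small positive $\nu$.} In either case, follow $\varphi_-$ up to the first passage that it enters with energy below $E_0+\nu\int q\,d\varphi$. The energy at the entrance
is at least $E_0$. Call this passage $0$, and shift the time and the lift of $\varphi$ so that it begins as it does for $\nu=0$. Continue $\varphi$ with the forces prescribed
by the itinerary, now including the terms with $\nu$. After passage $1$ the energy is at least $E_0-o(1)$ and grows by a fixed amount at each revolution, so
$e_{c'}\varphi'\to+\infty$.

The hypothesis of Lemma 2 holds uniformly in $\nu$ and $\varphi_-$. Indeed, the gaps have bounded length, and at a high speed the number of passages per unit time is of order
$|\varphi'|$, while each contributes an amount of order $1/|\varphi'|$ to $\int Q$. Let $\zeta$ be the bounded solution of (\ref{itin}), with the same partition of unity as before.
It gives a solution of (\ref{lim}) with properties 1 and 3 provided the strict inequalities used above persist. These are $|\zeta|<\sigma$ during the passages and, in case (A), the
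inequalities for $|\zeta-\zeta_1|$ in the band.

Suppose that one of them fails at times $\tau_i$ for a sequence $\nu_i\to0$. Along a subsequence, the translates of $(Q,h)$ by $\tau_i$ converge weakly-$*$. If the $\tau_i$ are bounded,
the limit comes from the connecting solution for $\nu=0$. If $|\tau_i|\to\infty$ and the energies stay bounded, it comes from a rotation with $E\geq E_0$. If the energies tend to
infinity, it is $(\bar q,0)$, where $\bar q$ is the mean of $q$. The bounded solutions of these three limits are the connecting solution, $\zeta_E$ and $0$. All of them satisfy the inequalities, which
contradicts Lemma 2(c). The third alternative, applied with $\nu$ fixed, also proves property 2. $\;\;\Box$\\

Fix such $q_P,H_P$ at all nodes, a small $q_0$, and a value of $\nu$ that suits all nodes. The network, the cut-off functions and $\Lambda$ were chosen earlier, so the field $f^*$ in (\ref{fstar})
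is as close to $f$ as we wish. In the next statement $(g,f)$ is an arbitrary perturbation, and norms are taken over the product of $\T^n$ and a fixed compact neighbourhood of the network.\\

\noindent{\bf Theorem 3.} {\em There are $\eta,C>0$ such that the following holds whenever $\eps>0$ and
\begin{equation}\label{eta}
\|f-f^*\|_{C^1}\leq\eta,\qquad \sqrt\eps\,(1+\|g\|_{C^1})\leq\eta^2 .
\end{equation}
For every bi-infinite walk in the network there are a solution of (\ref{sys}) and times $t_j$, with $C^{-1}\leq\eps(t_{j+1}-t_j)\leq C$, such that $I(t)$ stays at a distance less than
$\delta/2$ from the $j$-th edge of the walk for $t\in[t_j,t_{j+1}]$.}\\

{\em Proof.} We carry a short, strongly expanded curve along the walk, and keep only a part of it at each step. We will choose a large number $R$ and then a small $\eta$.
Unless stated otherwise, constants depend on neither of them. Primes denote derivatives in $\tau=\sqrt\eps\,t$.

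{\em Motion between two nodes.} Consider the part $y_0\leq y\leq y_1$ of a channel $c$ between consecutive nodes. Let $\ell$ be its label, $\zeta=\zeta_c$ and
$d=\min(y-y_0,y_1-y)$. We work in the region
$$D=\{|\zeta|<\sigma/4,\ \ |x|<\sqrt\eps,\ \ |z|<z_0,\ \ d>R\sqrt\eps/2\},$$
where $z_0$ is a small constant. All terms of $f_1(\theta,I)-f_1(-\theta,I)$ vanish in $D$, except the term of $c$ itself. Hence
$$f^*=\bar f+\sum_jF_j(k_j\cdot\theta,\zeta,I),\qquad \bar f=\mu^2\,(\zeta\,\partial_x+\nu\,\partial_y-\nu\Lambda z\,\partial_z).$$
Here $\mu=\mu(I)\in(0,1]$ is the square root of the mean of $A$, the sum is finite, and each $F_j$ has zero mean in its first argument. By the definition of a network and by (\ref{yk}),
$|x_{k_j}|\geq d/C$ on the support of $F_j$ in $D$.

Let $S_j$ be the zero-mean primitive of $F_j$ in the first argument, and put
$$\tilde I=(\tilde x,\tilde y,\tilde z)=I-\eps\sum_jS_j/x_{k_j}=I+O(\eps/d).$$
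In the scaled metric $|d\theta|+|dI|/\sqrt\eps$, the differential of this change of variables differs from the identity by $O(1/R)$. Differentiation gives
$$\frac{\tilde I'}{\sqrt\eps}=\bar f+(f-f^*)-\sum_j\Big[\eps F_j\frac{k_j\cdot g}{x_{k_j}}
+\partial_\zeta S_j\,\frac{x+\eps\,\ell\cdot g}{x_{k_j}}+\eps\,\partial_I\Big(\frac{S_j}{x_{k_j}}\Big)f\Big].$$
The last sum is $O(\sqrt\eps/d)$, and so are its derivatives by $\partial_\theta$ and $\sqrt\eps\,\partial_I$. Put $u_\pm=\zeta\pm\tilde x/(\mu\sqrt\eps)$. Since
$\zeta'=x/\sqrt\eps+\sqrt\eps\,\ell\cdot g$, we obtain
\begin{equation}\label{tube}
u_\pm'=\pm\mu u_\pm+{\cal E},\qquad \tilde y'=\sqrt\eps\,(\nu\mu^2+{\cal E}),\qquad
\tilde z'=\sqrt\eps\,(-\nu\mu^2\Lambda\tilde z+{\cal E}),
\end{equation}
where each ${\cal E}$ stands for a term of size $O(\eta+\sqrt\eps/d)=O(\eta+1/R)$. Put $\rho=\sigma/20$ and define the tube $N\subset D$ by
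$$|u_\pm|\leq\rho,\qquad y_0+R\sqrt\eps\leq\tilde y\leq y_1-R\sqrt\eps,\qquad|\tilde z|\leq z_0/2 .$$
For large $R$ and small $\eta$, orbits leave $N$ transversely through the faces $u_+=\pm\rho$ and enter it through the faces $u_-=\pm\rho$, and $\tilde y$ increases at a rate of order $\sqrt\eps$.

By the same estimates, a tangent vector $v=(v_1,v_2)=(\delta\theta,\delta\tilde I/\sqrt\eps)$ obeys
$$v'=\big(M(I)+O(\eta+1/R)\big)v,\qquad Mv=\big(D\omega\,v_2,\ \mu^2(\ell\cdot v_1)\,\partial_x\big).$$
The functional $U(v)=\ell\cdot v_1+dx(v_2)/\mu$ satisfies $UM=\mu U$. The only eigenvalues of $M$ on $\ker U$ are $-\mu$ and $0$. Choose on $\ker U$ a Euclidean norm, smooth in $I$,
in which $\langle Mv,v\rangle\leq\frac\mu4\|v\|^2$. Write $v=U(v)v^u+v^c$, where $Mv^u=\mu v^u$ and $v^c\in\ker U$. Recall that $I'=O(\sqrt\eps)$. Hence, for any fixed $C_0$, if $R$ is large and
$\eta$ is small, the cones $\|v^c\|\leq C_0|U(v)|$ are forward invariant along orbits in $N$, and in them $|U(v)|$ grows at an exponential rate of at least $\mu/2$.

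To fix $C_0$, consider at a node $P$ with the pair $(k,\ell)$ the linear system
\begin{equation}\label{var}
v_1'=D\omega(P)\,v_2,\qquad v_2'=\partial_\varphi F_P\;(k\cdot v_1)+\partial_\psi F_P\;(\ell\cdot v_1)
\end{equation}
along a solution from Theorem 2. Let $\xi$ be given by Lemma 2(a). By property 3, the formulas $v_2=\int_{-\infty}^\tau\xi\,\partial_\psi F_P$ and $v_1=\int_{-\infty}^\tau D\omega(P)\,v_2$ define a
solution $v^*$ with $k\cdot v_1=0$ and $\ell\cdot v_1=\xi$. It satisfies $|v^*|\leq C_*\xi$ with a uniform constant $C_*$, while $U(v^*)=\xi+\xi'/\mu\geq\xi$ for every channel containing $P$. We take $C_0$ so large that
the cones contain all vectors with $|v|\leq4C_*|U(v)|$.

Call a $C^1$-curve in $N$ {\em unstable} if it is tangent to the cones and joins the two faces $u_+=\pm\rho$. Since $du_+=U+O(\sqrt\eps)$, the function $u_+$ is strictly monotone on such a curve, and
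its scaled length is bounded. Call an unstable curve {\em initial} if $|\tilde z|\leq\sqrt\eta$ and $\tilde y-y_0\leq\sqrt\eta$ on it. An example is a segment in the direction $v^u$ through a point with
$u_\pm=0$, $\tilde z=0$ and $\tilde y=y_0+\sqrt\eta/2$.

Along an orbit in $N$ we have $\int\sqrt\eps\,|{\cal E}|\,d\tau=O(\eta+\sqrt\eps\,|\log\eps|)=O(\eta)$. Thus orbits that start on an initial curve keep $|\tilde z|\leq2\sqrt\eta$ while they stay in $N$. By the
behaviour on the faces and the invariance of the cones, those of its points that have not yet left $N$ form an unstable curve at each moment. This continues until the curve touches the face
$\tilde y=y_1-R\sqrt\eps$, which takes a time $\tau$ of order $1/\sqrt\eps$. We call the curve at that moment {\em terminal}. By (\ref{tube}), on a terminal curve
\begin{equation}\label{zend}
|\tilde z|\leq e^{-\Lambda L/2}\sqrt\eta+O(\eta).
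\end{equation}

{\em Passage through a node.} Let the tube end at the node $P$. Let $c'=c$ if $P$ is a crossing, and let $c'$ be any channel starting at $P$ otherwise. We claim that there is $\tau_*$ such that, for
all small $\eta$, every terminal curve contains an arc whose image after some time $\tau\leq\tau_*$ is an initial curve in the tube of $c'$ that starts at $P$.

Suppose not. Then there are $\eta_i\to0$, systems satisfying (\ref{eta}) with $\eta=\eta_i$, and terminal curves $\Gamma_i$ for which this fails at all times up to $i$. We may assume that $P,c,c'$ do not depend
on $i$, and that the curves become terminal at $\tau=0$. From now on $\mu=\mu(P)=\sqrt{\bar q}$.

Along orbits of points of $\Gamma_i$, on any bounded time interval, $I\to P$ and $(x_k,x_\ell)/\sqrt\eps$ stays bounded. The harmonics omitted in the definition of $F_P$ have frequencies of order
$1/\sqrt\eps$ there, so they and their $\theta$-derivatives tend to zero weakly. Consequently, along a subsequence, $(\varphi,\psi)$ and $(x_k,x_\ell)/\sqrt\eps$ converge to a solution of (\ref{lim}) and to
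its velocity. Likewise, tangent vectors $(\delta\theta,\delta I/\sqrt\eps)$ normalized at $\tau=0$ converge to a solution of (\ref{var}) along this limit orbit.

For $\tau\leq0$ every limit orbit has $|\zeta_c|\leq\rho$, so it solves (\ref{win}). It also has $e_c\varphi'\leq-R+1$ there, and $e_c\varphi'\to-\infty$ as $\tau\to-\infty$. A limit $v$ of unit tangent vectors to
$\Gamma_i$ decays exponentially as $\tau\to-\infty$, by the expansion in the cones. For $\tau\leq0$, both $\delta\varphi=k\cdot v_1$ and $\varphi'$ solve the linearization of the first equation in (\ref{win}).
Their Wronskian is constant, and it tends to zero because $\varphi'$ grows at most linearly. So $\delta\varphi$ is a multiple of $\varphi'$, and since it decays, $\delta\varphi=0$. Then $\delta\psi=\ell\cdot v_1$
solves $\delta\psi''=q(\varphi)\,\delta\psi$, so it is a multiple of $\xi$. This multiple is non-zero, since otherwise (\ref{var}) and the decay would give $v=0$.

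This holds for every sequence of points of $\Gamma_i$, and the curves have bounded scaled length. Hence, along a subsequence, all limit orbits have the same component $\varphi=\varphi_-$ for $\tau\leq0$.
Let $(\varphi,\psi^*)$ be the solution that Theorem 2 assigns to $\varphi_-$. By Lemma 2(a), every limit orbit has the form
\begin{equation}\label{leaf}
(\varphi,\ \psi^*+\beta\xi),\qquad \beta=const,
\end{equation}
for $\tau\leq0$. Thus the projections of $\Gamma_i$ to the phase space of (\ref{lim}) converge, together with their tangent directions, to a segment parametrized by $\beta$. Up to $O(1/R)$, the limit of $u_+$ on this segment is
$\zeta_c+\zeta_c'/\mu$. By property 2, this expression is smaller than $\rho/2$ in absolute value at $\beta=0$ if $R$ is large. As $u_+=\pm\rho$ at the ends, $\beta=0$ is an interior point of the segment.

Take a large $\tau_1$ and put $\beta_1=2\rho/(\xi+\xi'/\mu)(\tau_1)$, so that $\beta_1\to0$ as $\tau_1\to\infty$. For $|\beta|\leq\beta_1$, formula (\ref{leaf}) gives a solution of (\ref{lim}) on all of $[0,\tau_1]$.
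On any fixed initial interval this follows from property 3. After a sufficiently long initial interval it follows from (\ref{win}), because there $|\zeta_{c'}|\leq3\rho<\sigma/4$ by property 2.

At the time $\tau_1$ these solutions have $e_{c'}\varphi'>R+1$. For large $i$, the image of the corresponding arc of $\Gamma_i$ therefore satisfies, in the coordinates of the next tube,
$$u_\pm=\beta\,(\xi\pm\xi'/\mu)+O(1/R)+o(1),$$
where $o(1)$ is small when $\tau_1$ and then $i$ are large. Thus $u_+$ runs over an interval containing $[-\rho,\rho]$. By Lemma 2(a), the ratio $|\xi-\xi'/\mu|/(\xi+\xi'/\mu)$ is at most a constant
smaller than $1$ and independent of $R$. Hence $|u_-|<\rho$ wherever $|u_+|\leq\rho$. The tangent vectors are close to multiples of $v^*(\tau_1)$, so they lie in the cones. Finally, $I$ has moved by
$O(\sqrt\eps)$, with a constant depending on $\tau_1$. By (\ref{zend}) and the choice of $\Lambda$, in the new coordinates $|\tilde z|<\sqrt{\eta_i}$ and $\tilde y-y_0<\sqrt{\eta_i}$ for large $i$. So the image contains an initial curve.
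This contradiction proves the claim.

Now fix a small $\eta$. Given a finite walk, start with an initial curve and apply the two steps in turn. We obtain nested arcs of the first curve, and any point of the last arc has an orbit that follows the walk
within a distance $O(\sqrt\eta)<\delta/4$. Each edge takes a time $t$ between $C^{-1}/\eps$ and $C/\eps$. For a bi-infinite walk, take a limit of the orbits that follow its finite pieces. $\;\;\Box$\\

To deduce Theorem 1, let ${\cal U}_+$ be the set of all $(g,f)\in{\cal R}^r$ such that $\|f-f^*\|_{C^1}<\eta$ for one of the fields $f^*$ constructed above, with its own network and its own $\eta$. This set is
open and dense. For $(g,f)\in{\cal U}_+$, condition (\ref{eta}) holds for all small $\eps>0$. Apply Theorem 3 to the walk from Lemma 1, and let $s$ map the time interval of the $j$-th block linearly
onto $[j\Delta,(j+1)\Delta]$. This gives the conclusion for $\eps>0$. The set ${\cal U}={\cal U}_+\cap(-{\cal U}_+)$ serves for both signs of $\eps$, and Theorem 1 is proved.

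Theorem 1 also gives Arnold's statement in its original form, together with the weak form of the quasi-ergodic hypothesis considered in \cite{KZ}.\\

\noindent{\bf Theorem 4.} {\em Let $n\geq3$. For $(g,f)$ in a residual subset of ${\cal R}^r$, for every compact $K\subset B$ and every $\delta>0$, there is $C$ such that for all small $\eps\neq0$
system (\ref{sys}) has an orbit that passes within $\delta$ of every point of $\T^n\times K$ in a time at most $C/|\eps|$. The $\delta$-neighbourhoods of any two given tori $I=const$ are
connected, in either order, in a time $O(1/|\eps|)$.}\\

{\em Proof.} Intersect the sets ${\cal U}$ over a compact exhaustion of $B$ and over $\delta=1,\frac12,\frac13,\dots$. Since $B$ is connected, the second assertion follows at once.
For the first we argue as in \cite{KZ}. By (\ref{nd}), the points with rationally independent frequencies are dense in $B$. Choose finitely many such points $I_j$ whose $\delta/2$-neighbourhoods cover $K$.
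There is $t_0$ such that every unperturbed orbit on $\T^n\times\{I_j\}$ becomes $\delta/4$-dense in this torus within the time $t_0$. There is also $\delta'>0$ such that, for small $\eps$, any solution
of (\ref{sys}) starting within $\delta'$ of this torus stays $\delta/4$-close to one of these orbits for the time $t_0$. It remains to apply Theorem 1, with accuracy $\delta'$, to a polygonal path through
all the $I_j$. $\;\;\Box$\\

The set ${\cal U}$ is defined by a condition on $f$ alone. Theorems 1 and 4 therefore remain true when $g$, or some of its components, is prescribed. With $\omega_n=1$ and $g_n=0$ this covers time-periodic
perturbations, starting with two and a half degrees of freedom. For $r=\infty$ they also hold within the class of reversible perturbations that preserve the volume $d\theta\,dI$. Indeed, an odd increment
$\hat f$ of $f$ has zero mean in $\theta$, and it is compensated by the even increment $-\nabla_\theta(\nabla_\theta^2)^{-1}{\rm div}_I\hat f$ of $g$.

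For $n=2$ the conclusion of Theorem 1 fails for every perturbation, once $K$ has interior points and $\delta$ is small. In this case each resonance is a level set of the direction $[\omega]\in\R P^1$. Given $\beta>0$, write $f$ as an odd trigonometric
polynomial plus a remainder of size $\beta$, and surround the resonant directions of this polynomial by intervals of total length $\beta$. Outside these intervals, one averaging step shows that $[\omega]$
moves at a speed $O(\beta\eps)$, up to oscillations of order $\eps$. Since $\beta$ is arbitrary, an orbit whose actions stay in a compact set needs a time much longer than $1/|\eps|$ to change $[\omega]$ by a fixed amount.

Finally, since ${\cal U}$ is open and dense, the analytic perturbations that it contains are $C^r$-dense. We have not proved that they are dense in the analytic topology. The construction uses forces with
small supports, most essentially in case (A) of Theorem 2, and the real-analytic version of Theorem 1 remains open.

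\end{document}
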